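\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{\sc Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Non-uniqueness of dilaton black holes]{Bifurcation and non-uniqueness of stationary black holes in Einstein--Maxwell--dilaton theory}
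\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that black hole uniqueness fails for the four-dimensional Einstein--Maxwell--dilaton equations whenever the coupling satisfies $\alpha^2>147/40$. For the same couplings, we obtain analytic, asymptotically flat, stationary black holes that are neither static nor axisymmetric. These solutions bifurcate from the Reissner--Nordstr\"om family. We also show that this family has a bifurcation value if and only if $\alpha^2>3$.
\end{abstract}

\maketitle

\section{Introduction}

Given a constant $\alpha\geq0$, the Einstein--Maxwell--dilaton equations for a Lorentzian $4$-metric $g$, a closed $2$-form $F$ and a function $\phi$ are the Euler--Lagrange equations of
\begin{equation}\label{eq:action}
\int\Big(-\tfrac12\scal(g)+|\dd\phi|^2+e^{-2\alpha\phi}|F|^2\Big)\vol_g,\qquad |F|^2=\tfrac12F_{ab}F^{ab},
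\end{equation}
see Gibbons and Maeda~\cite{gm}. The values $\alpha=1$ and $\alpha=\sqrt3$ come from string theory and from Kaluza--Klein theory.

Without the dilaton, analytic stationary black holes with connected nondegenerate horizon are well understood. They are axisymmetric if the horizon rotates (Hawking~\cite{hawking}) and static if it does not (Sudarsky and Wald~\cite{sw}). In both cases they belong to the Kerr--Newman family. See \cite{cch} for a survey, and \cite{hkwx,hllz} for recent progress in vacuum.

With the dilaton, static uniqueness is due to Masood-ul-Alam~\cite{mua} and Mars and Simon~\cite{ms}, for $\alpha=1$ and for purely electric or purely magnetic fields. Yazadjiev~\cite{yaz} proved that, if $\alpha^2\leq3$, an axisymmetric black hole is determined by its angular momentum, its charges, the limit of $\phi$ at infinity, and the product of surface gravity and horizon area (which stands in for the mass). His proof uses harmonic maps into a target of nonpositive curvature, and this curvature condition is lost for $\alpha^2>3$. The following was thus left open:

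\begin{question}
For arbitrary $\alpha$, is a stationary black hole determined by its mass, angular momentum, charges and asymptotic dilaton? Must it at least be static or axisymmetric?
\end{question}

In this paper, we answer both parts in the negative. The closest earlier work is numerical. Kleihaus, Kunz and Navarro-L\'erida~\cite{kkn} found, for $\alpha^2>3$, axisymmetric non-static black holes with nonrotating horizon that branch off the static ones. In other matter models, static black holes without rotational symmetry were found perturbatively by Ridgway and Weinberg~\cite{rw} and numerically by Herdeiro, Radu, Sanchis-Gual and Font~\cite{hrsf}. Among rigorous results, Chodosh and Shlapentokh-Rothman~\cite{csr} obtained axisymmetric bifurcations of the Kerr metric with a massive complex scalar field. Chru\'sciel, Delay and Klinger~\cite{cdk} constructed asymmetric black holes with negative cosmological constant, whose asymmetry is prescribed at infinity.

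Our solutions issue from the Reissner--Nordstr\"om black holes with equal electric and magnetic charges, which solve the equations for every $\alpha$, with $\phi=0$. Up to scale, these form a family $g_q$, $0<q<1$, that becomes extremal as $q\to1$. Our main results (Theorems~\ref{thm:rigid}, \ref{thm:nonunique}, \ref{thm:nonstatic} and \ref{thm:nosym}) are as follows.
\begin{itemize}
\item[(i)] If $\alpha^2\leq3$, the family is locally rigid, in the sense of Definition~\ref{def:bif}.
\item[(ii)] If $\alpha^2>3$, non-static black holes with nonrotating horizon bifurcate from it. This proves the prediction of \cite{kkn}.
\item[(iii)] If $\alpha^2>\frac{147}{40}$, there is a sequence of bifurcation values converging to $1$ whose solutions are axisymmetric and non-static. Each has the same mass, angular momentum, charges and asymptotic dilaton as a Reissner--Nordstr\"om black hole.
\item[(iv)] If $\alpha^2>\frac{147}{40}$, there is also such a sequence whose solutions are non-static and have no Killing field other than time translation.
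\end{itemize}
We do not decide uniqueness in the remaining range $3<\alpha^2\leq\frac{147}{40}=3.675$, see Section~\ref{sec:final}.

The strategy comes from the work of Bettiol and Piccione~\cite{bp} on the Yamabe problem for homogeneous spheres. One follows a degenerating family of highly symmetric critical points, separates variables in the second variation, and converts each jump of the Morse index into solutions with less symmetry. Here the degeneration is the formation of a long throat as $q\to1$.

The action \eqref{eq:action} has infinite index and coindex, so this cannot be done directly. We first solve the Einstein and Maxwell equations for each small prescribed $\phi$. This leaves a functional of a single function, with finite Morse index. Its negative directions arise because, on a dyonic background, the dilaton mixes with the \emph{axial} perturbations, as an axion would. Linear instabilities caused by such a mixing were found by Donos and Gauntlett~\cite{dg} and Bo\v{s}kovi\'c et al.~\cite{bbciw}. The principle that an unstable throat destabilizes near-extremal black holes is developed in \cite{dr,hi}.

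Section~\ref{sec:var} sets up the reduced functional and the bifurcation criterion. The linearized Einstein and Maxwell equations are analyzed in Section~\ref{sec:lin}, and the Morse index in Section~\ref{sec:index}. The main theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:final} comments on the range of couplings.

\section{Variational setup for stationary black holes}\label{sec:var}

By a \emph{black hole} we mean a real analytic, stationary, asymptotically flat solution, with $\phi\to0$ at infinity, whose exterior is globally hyperbolic and bounded by a bifurcate Killing horizon with section $S^2$. Set $G=e^{-2\alpha\phi}{*F}$. The charges $P$ and $Q$ are the fluxes of $F/4\pi$ and $G/4\pi$. We abbreviate Reissner--Nordstr\"om by RN.

\subsection{The spherically symmetric family}
For $0<q<1$ and $r>1$, let
\begin{equation*}
g_q=-f\,\dd t^2+\frac{\dd r^2}{f}+r^2g_{S^2},\qquad f=\Big(1-\frac1r\Big)\Big(1-\frac{q^2}{r}\Big).
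\end{equation*}
The mass is $M=\frac12(1+q^2)$ and the surface gravity is $\kappa=\frac12(1-q^2)$. Let $\Psi=q/r$ and $E_q=\dd\Psi\wedge\dd t$. Choose the orientation so that $*E_q=q\epsilon$, where $\epsilon$ is the area form of the unit sphere. The form $F_q=(E_q+*E_q)/\sqrt2$ has $|F_q|^2=0$. Hence $(g_q,F_q,0)$ is a black hole for all $\alpha$, with $P=Q=q/\sqrt2$.

\subsection{Function spaces}
As in \cite{cdk}, we express regularity at the horizon by a complex change of the time coordinate. Let $s=\sqrt{r-1}$, and regard $(s,\tau)$ as polar coordinates on $\R^2$. The substitution $\kappa\,\dd t=i\,\dd\tau$ turns $t$-independent tensors into complex, rotation-invariant tensors on $(\R^2\setminus\{0\})\times S^2$, and commutes with the field equations. It turns $g_q$ into a smooth Riemannian metric on $X=\R^2\times S^2$.

A $t$-independent real tensor is \emph{regular} if its transform extends to $X$. Let $\Cc^k_\nu$ be the space of those whose extension is of class $C^{k,1/2}$ and is $O(r^\nu)$ in the usual weighted H\"older sense. We identify these spaces for different $q$ by means of orthonormal coframes, so that the operators below are analytic in $q$. Spacetime integrals are taken per unit time.

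On invariant tensors, our operators are second order elliptic systems on $X$, asymptotic to homogeneous constant coefficient systems on $\R^3$. We use the following standard facts about them, see \cite{lm,bartnik}.
\begin{itemize}
\item They are Fredholm from $\Cc^{k+2}_\nu$ to $\Cc^k_{\nu-2}$ if $\nu\notin\mathbb Z$.
\item The kernel does not change as $\nu$ varies between consecutive integers.
\item The cokernel is the kernel of the adjoint in weight $-1-\nu$.
\end{itemize}
In particular, symmetric operators have index zero in weight $-3/4$.

Let $\delta$ be the divergence of $g_q$, with adjoint $\delta^*\xi=\frac12\Lie_\xi g_q$. Integration by parts on $X$ shows that $\Box$ and $\delta\delta^*$ are injective in negative weights. Hence they are surjective in weight $1/4$. The only Killing fields in $\Cc^4_{1/4}$ are the multiples of $\partial_t$. Therefore the finite-dimensional space
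\begin{equation*}
\mathcal T_q=\{\delta^*\xi:\ \xi\in\Cc^4_{1/4},\ \delta\delta^*\xi=0\},
\end{equation*}
which accounts for translations, is analytic in $q$. Let $\Pi$ be the orthogonal projection onto $\mathcal T_q$ in $L^2(X,r^{-4}\vol)$.

\begin{lemma}\label{lem:pot}
The map $(A,c)\mapsto\dd A+cE_q$ is an isomorphism from $\{A\in\Cc^3_{-3/4}:\delta A=0\}\times\R$ onto the space of closed $2$-forms in $\Cc^2_{-7/4}$ with zero flux.
\end{lemma}

\begin{proof}
Given such a form $\omega$, there is a unique $c$ for which $\omega-cE_q$ has zero integral on the planes $\R^2\times\{y\}$. Take a primitive on $\{0\}\times S^2$ and integrate radially in $\R^2$. This gives a primitive in $\Cc^2_{-3/4}$. Adding $\dd\chi$ for a suitable $\chi\in\Cc^3_{1/4}$ makes it coclosed, and then it lies in $\Cc^3_{-3/4}$ by elliptic regularity. It is unique, because harmonic functions in $\Cc^3_{1/4}$ are constant.
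\end{proof}

\subsection{The reduced functional}
We look for solutions
\begin{equation*}
g=g_q+h,\qquad F=F_q+\dd A+cE_q,\qquad h,A,\phi\in\Cc^3_{-3/4},\quad c\in\R.
\end{equation*}
Let $\mathbf E$, $\mathbf M$, $\mathbf D$ be the variational derivatives of one half of \eqref{eq:action} with respect to $h$, $A$, $\phi$. We view them as tensors by means of $g_q$ and its volume form. Consider the system
\begin{gather}
\mathbf E+\delta^*\delta h+r^{-4}\Pi h=0,\qquad \mathbf M+\dd\delta A=0,\qquad\int E_q\wedge(G-G_q)=0,\label{eq:EM}\\
\mathbf D=0,\label{eq:D}
\end{gather}
where $G_q=*F_q$. The integral is, up to sign and an additive constant, the variational derivative with respect to $c$.

The left-hand sides define an analytic map, whose tensor components lie in $\Cc^1_{-11/4}$. With the appropriate sign for the integral, its derivative is symmetric, because the boundary terms at infinity are $O(r^{-1/2})$. The system is elliptic: the symbol of the linearized Einstein tensor is symmetric, and its kernel is the image of the symbol of $\delta^*$. Throughout, smallness is understood locally uniformly in $q$.

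\begin{lemma}\label{lem:gauge}
Solutions of \eqref{eq:EM} satisfy $\delta A=0$, $\dd G=0$ and $P=Q=q/\sqrt2$. Small solutions of \eqref{eq:EM} and \eqref{eq:D} also satisfy $\delta h=0$ and $\Pi h=0$, and they are black holes whose horizon is generated by $\partial_t$. The linearizations of all these identities hold for solutions of the linearization of \eqref{eq:EM} at the origin.
\end{lemma}

\begin{proof}
Since $\delta\mathbf M=0$, the second equation gives $\Box\delta A=0$. So $\delta A=0$ and $\dd G=0$. Writing $E_q=\dd((\Psi-q)\dd t)$ and using Stokes' theorem, the third equation says that $Q$ is unchanged.

If also $\mathbf D=0$, the Bianchi identity shows that the tensor density $S=\delta^*\xi+r^{-4}k$, where $\xi=\delta h$ and $k=\Pi h$, has zero $g$-divergence. We claim that
\begin{equation*}
\Cc^2_{-7/4}\times\mathcal T_q\ni(\xi,k)\longmapsto\dv_gS\in\Cc^0_{-15/4}
\end{equation*}
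is injective. Injective Fredholm operators form an open set, so we may assume $g=g_q$. Write $k=\delta^*\eta$. Pairing $\delta S=0$ with $\bar\eta$ on $X$ and using $\delta k=0$, we get $\int r^{-4}|k|^2=0$. Then $\delta\delta^*\xi=0$, so $\xi=0$, proving the claim. At the linear level \eqref{eq:D} is not needed, as it enters the Bianchi identity through the quadratic term $\mathbf D\,\dd\phi$.

Thus $(g,F,\phi)$ solves the field equations. Once $\Pi h=0$, the triple $(h,A,\phi)$ solves a local analytic elliptic system, so it is analytic on $X$. Near $s=0$, expand it in powers of $se^{\pm i\tau}$, and replace these by the Kruskal coordinates $se^{\pm\kappa t}$. This extends the solution analytically across a bifurcate Killing horizon of $\partial_t$. The exterior is globally hyperbolic, since $h$ is uniformly small in an orthonormal frame of $g_q$. Finally, the constant coefficient part of the system at infinity has source $O(r^{-7/2})$, so the fields in fact decay as $O(r^{-1})$.
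\end{proof}

Let $I=\,]0,1[\,\setminus\{1/\sqrt3\}$. In Proposition~\ref{prop:nondeg} we show that, for $q\in I$, the linearization of \eqref{eq:EM} in $(h,A,c)$ is an isomorphism. By the Implicit Function Theorem, \eqref{eq:EM} then has a unique small solution $(h,A,c)$ for each small $\phi$. Let $\mathcal G_q(\phi)$ be the value of $\mathbf D$ on this solution. The map $\mathcal G_q$ is analytic and has symmetric derivative. So it is the gradient of the \emph{reduced functional}
\begin{equation*}
\mathcal A_q(\phi)=\int_0^1\!\!\int\mathcal G_q(\varsigma\phi)\,\phi\;\vol_{g_q}\,\dd\varsigma .
\end{equation*}

\begin{proposition}\label{prop:O3}
Small critical points of $\mathcal A_q$ are black holes. The functional $\mathcal A_q$ is invariant under the action of $\OO(3)$ given by $\gamma\cdot\phi=(\det\gamma)\,\phi\circ\gamma^{-1}$.
\end{proposition}

\begin{proof}
The first claim is Lemma~\ref{lem:gauge}, and invariance under $\SO(3)$ is clear. Let $\iota$ be the antipodal map of $S^2$, and consider the duality
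\begin{equation*}
(g,F,\phi)\longmapsto(\iota^*g,-\iota^*G,-\iota^*\phi).
\end{equation*}
It fixes $(g_q,F_q,0)$, preserves the Maxwell equations and exchanges $P$ and $Q$. It pulls back the stress tensor by $\iota$, and sends $\mathbf D$ to $-\iota^*\mathbf D$. By Lemma~\ref{lem:pot}, it maps small solutions of \eqref{eq:EM} to small solutions. Their uniqueness gives $\mathcal G_q(-\iota^*\phi)=-\iota^*\mathcal G_q(\phi)$.
\end{proof}

\subsection{Bifurcation and local rigidity}
Let $J_q=\dd\mathcal G_q(0)$, and let $\Qq_q(\phi)=\int\phi J_q\phi$ be the second variation of $\mathcal A_q$ at the origin.

\begin{definition}\label{def:bif}
We call $q_*\in I$ a \emph{bifurcation value} if there are $q_j\to q_*$ and nonzero critical points $\phi_j\to0$ of $\mathcal A_{q_j}$. Otherwise, the family is \emph{locally rigid} at $q_*$. We call $q_*$ a \emph{degeneracy value} if $\ker J_{q_*}\neq0$. For a closed subgroup $\Gamma\subset\OO(3)$, the \emph{Morse index} $N^\Gamma(q)$ is the maximal dimension of a space of $\Gamma$-invariant functions on which $\Qq_q$ is negative definite.
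\end{definition}

Lemma~\ref{lem:J} will show that $J_q$ is Fredholm of index zero and that degeneracy values are isolated. It will also show that $\Qq_q$ is a continuous family of compact perturbations of the Dirichlet form. In particular, $N^\Gamma(q)$ is finite and can only change at degeneracy values.

\begin{proposition}\label{prop:criterion}
If $q_*\in I$ is not a degeneracy value, the family is locally rigid at $q_*$. If $N^\Gamma$ takes different values on the two sides of $q_*$, then $q_*$ is a bifurcation value, and the $\phi_j$ can be chosen $\Gamma$-invariant. Moreover, a subsequence of $\phi_j/\|\phi_j\|$ converges to a nonzero element of $\ker J_{q_*}$.
\end{proposition}

\begin{proof}
The first claim follows from the Implicit Function Theorem, and the last from the Fredholm property.

For the second, apply the Lyapunov--Schmidt reduction to $\Gamma$-invariant functions. It gives a smooth family of functions on $(\ker J_{q_*})^\Gamma$, whose critical points correspond to the $\Gamma$-invariant critical points of $\mathcal A_q$. On the chosen complement of this kernel, $\Qq_q$ is nondegenerate and has constant index for $q$ near $q_*$. The Hessian of the reduced function at the origin is the corresponding Schur complement. It is therefore nondegenerate for $q\neq q_*$, and its index jumps at $q_*$. In finite dimensions, such a jump forces nonzero critical points to accumulate at $(q_*,0)$, see \cite[Thm 2.1]{smwas}.
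\end{proof}

\section{The linearized Einstein and Maxwell equations}\label{sec:lin}

\subsection{Separation of variables}
Consider a solution of the linearization of \eqref{eq:EM}, with $\phi$ prescribed. Dots denote first variations. It is convenient to use the closed form $\widetilde F=(F-G)/\sqrt2$, which equals $E_q$ on the background and has zero flux.

The form $E=e^{-\alpha\phi}(F-*F)/\sqrt2$ has the same Maxwell stress tensor as $e^{-\alpha\phi}F$. To first order,
\begin{equation*}
E=\widetilde F-\alpha\phi\,{*\widetilde F},\qquad (F+G)/\sqrt2=*\widetilde F+2\alpha\phi\widetilde F,
\end{equation*}
and $e^{-2\alpha\phi}|F|^2=\langle E,*E\rangle=\langle\widetilde F,*\widetilde F\rangle-2\alpha q^2r^{-4}\phi$. In particular, the stress tensor agrees to first order with that of $\widetilde F$. So the linearized field equations, including the expression for $\dot{\mathbf D}$, are those of the Lagrangian
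\begin{equation}\label{eq:axion}
-\tfrac12\scal(g)+|\widetilde F|^2+|\dd\phi|^2+2\alpha^2q^2r^{-4}\phi^2-2\alpha\phi\langle\widetilde F,*\widetilde F\rangle
\end{equation}
at $(g_q,E_q,0)$. They are invariant under $\OO(3)$, and under $t\mapsto-t$ combined with $(\widetilde F,\phi)\mapsto-(\widetilde F,\phi)$.

Let $Y$ be a spherical harmonic of degree $\ell$ with $\int Y^2\epsilon=1$, and set $\lambda=\ell(\ell+1)$. Let $\Xi=-{*\dd Y}$ on the unit sphere, so that $\dd\Xi=\lambda Y\epsilon$. By the above symmetries, the perturbations associated with $Y$ split into three uncoupled types.
\begin{itemize}
\item[(S)] The metric stays static, $\widetilde F$ varies by $\dd\dot\Psi\wedge\dd t$, and $\phi=0$.
\item[(P)] $h=-2f\theta\,\dd t$ with $\theta=\theta_1(r)Y\dd r+\theta_2(r)\dd Y$, the form $\widetilde F$ varies by a multiple of $\dd r\wedge\dd Y$, and $\phi=0$.
\item[(A)] $h=2r^2\Omega(r)\,\Xi\,\dd t$, the form $\widetilde F$ varies by $\dd(a(r)\Xi)$, and $\phi=\varphi(r)Y$.
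\end{itemize}
Type (A) consists of the odd-parity perturbations of Moncrief~\cite{moncrief}, together with the dilaton. Regularity gives $\Omega(1)=0$. At infinity, $\varphi$, $a/r$ and $r\Omega$ are $O(r^{-3/4})$, with the corresponding bounds on derivatives. We call such radial functions \emph{admissible}.

For type (A), the shift vector $\Omega\,\Xi^\sharp$ is divergence-free. So the gravitational term in \eqref{eq:axion} contributes $-\frac12|K|^2$, where $K$ is the second fundamental form of the $t$-slices. On the unit sphere, $\int|\Xi|^2=\lambda$ and $\int|\delta^*\Xi|^2=\frac12\lambda(\lambda-2)$. The quadratic part of the action is therefore
\begin{multline}\label{eq:E}
\Ee(\varphi,a,\Omega)=\int_1^\infty\Big[r^2f\varphi'^2+\Big(\lambda+\frac{2\alpha^2q^2}{r^2}\Big)\varphi^2-\frac{4\alpha q\lambda}{r^2}\varphi a+\lambda fa'^2+\frac{\lambda^2}{r^2}a^2\\
+\lambda\Big(2qa\Omega'-\frac{r^4}{4}\Omega'^2-\frac{(\lambda-2)r^2}{4f}\Omega^2\Big)\Big]\dd r .
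\end{multline}
The term $2qa\Omega'$ comes from the contribution of the shift to the electric field, after an integration by parts. For $\ell\geq1$, the Maxwell and Einstein equations read
\begin{equation}\label{eq:axial}
-(fa')'+\frac{\lambda a}{r^2}+q\Omega'=\frac{2\alpha q\varphi}{r^2},\qquad\Big(qa-\frac{r^4}4\Omega'\Big)'=-\frac{(\lambda-2)r^2}{4f}\Omega .
\end{equation}
Multiplying them by $a$ and $\Omega$ and integrating, we obtain
\begin{equation}\label{eq:energy}
\int_1^\infty\Big(fa'^2+\frac{\lambda a^2}{r^2}+\frac{r^4}4\Omega'^2+\frac{(\lambda-2)r^2}{4f}\Omega^2\Big)\dd r=2\alpha q\int_1^\infty\frac{\varphi a}{r^2}\,\dd r .
\end{equation}

\subsection{Nondegeneracy}
We first treat type (S), by a linear version of the argument of Israel~\cite{israel}. A perturbation is \emph{pure gauge} if it equals $\Lie_\xi(g_q,E_q)$ for a regular vector field $\xi=O(r^{1/4})$.

\begin{lemma}\label{lem:static}
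Smooth solutions of type {\rm(S)} are pure gauge if $\ell\geq1$, and also if $\ell=0$ and $q\in I$.
\end{lemma}

\begin{proof}
Let $\ell\geq1$, and let $u$ be the lapse, so that $u^2=f$ on the background. On the $t$-slices, the static equations give $\dv(u^{-1}\nabla\Psi)=0$ and $u\Delta u=|\dd\Psi|^2$. Hence $Z=u^2-\Psi^2+2M\Psi/q$ solves $\dv(u^{-1}\nabla Z)=0$. Since $Z\equiv1$ on the background, $\dot Z$ solves the same equation. It vanishes on the horizon and at infinity, so $\dot Z=0$.

The Euclidean Laplacian of $\dot\Psi$ is $O(r^{-15/4})$. As $\ell\geq1$, this gives $\dot\Psi=O(r^{-7/4})$. Moreover, $\dot\Psi=O(s^2)$ at the horizon. So $q^{-1}r^2\dot\Psi\,\partial_r$ is an allowed gauge field. Using it, we arrange $\dot\Psi=0$, and hence $\dot u=0$. Another allowed field, tangent to the spheres and obtained by integration from infinity, removes the mixed terms of $h$. We are left with
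\begin{equation*}
h=2b\,\dd\rho^2+r^2B,\qquad\dd\rho=\dd r/u,
\end{equation*}
where $B$ is tangent to the spheres. Both $b$ and $B$ tend to zero at infinity, and regularity forces $b=0$ on the horizon.

The Maxwell equation gives $\partial_\rho(\frac12\tr B-b)=0$, so $\tr B=2b$. The mean curvature $H$ of the spheres thus varies by $\partial_\rho b-Hb$. Let $\nu$ be their unit normal and $\mathrm{II}$ their second fundamental form. The spacetime Ricci curvature vanishes on radial null vectors, which means that
\begin{equation*}
\partial_\nu H+|\mathrm{II}|^2+e^{-b}\Delta e^b=H\,\partial_\nu u/u,
\end{equation*}
where now $\Delta$ is the Laplacian of the induced metric. In the linearization of this identity, the terms of order zero cancel by the background equation. What remains is
\begin{equation*}
\partial_\rho^2b-\frac{\partial_\rho u}{u}\,\partial_\rho b+\frac1{r^2}\Delta_{S^2}b=0 .
\end{equation*}
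By the maximum principle, $b=0$. The Codazzi equation $\dv\mathrm{II}-\dd H=\dd(\partial_\nu u)/u$ now shows that $\partial_\rho B$ is trace-free and divergence-free on $S^2$. Hence $\partial_\rho B=0$, and $B=0$.

Let $\ell=0$. The charge is unchanged, by Lemma~\ref{lem:gauge}. By Birkhoff's theorem in linearized form, the perturbation on $r>1$ is a variation of the RN mass plus the Lie derivative along $\dot r\,\partial_r$. Here $\dot r$ is the variation of the area radius, and the horizon radius $r_+$ varies by $\dot r(1)$. Regularity on $X$ forces the surface gravity $(r_+^2-q^2)/2r_+^3$ to be unchanged. Its derivative at $r_+=1$ is $\frac12(3q^2-1)\neq0$. So the mass is unchanged, and $\dot r\,\partial_r$ is regular.
\end{proof}

\begin{proposition}\label{prop:nondeg}
For $q\in I$, the linearization of \eqref{eq:EM} in $(h,A,c)$ is an isomorphism. On perturbations with no $\ell=0$ component, this holds for all $q\in\,]0,1[$.
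\end{proposition}

\begin{proof}
The operator has index zero, so it suffices to prove injectivity. Its kernel is a finite-dimensional representation of $\SO(3)$ consisting of smooth tensors. We may therefore consider one harmonic at a time, with $\phi=0$. Type (A) vanishes by \eqref{eq:energy}, and type (S) is pure gauge by Lemma~\ref{lem:static}.

For type (P), write the variation of $\widetilde F$ as $\dd\Psi\wedge\theta+\mathcal B$. The spatial Hodge duals $\hat*\mathcal B$ and $\hat*\dd\theta$ are radial multiples of $\Xi$, and such a form is closed only if it vanishes. The Maxwell equation gives $\dd(u\,\hat*\mathcal B)=0$, so $\mathcal B=0$. The Einstein equation then gives $\dd(u^3\hat*\dd\theta)=0$, so $\theta=\dd\chi$. This perturbation is pure gauge, with $\xi=\chi\partial_t$.

Thus $h=2\delta^*\xi$. Since $\delta h=0$ and $\Pi h=0$, we get $h=0$ and $\xi\in\R\partial_t$. Then $\widetilde F$, and hence $F$, is unchanged. By Lemma~\ref{lem:pot}, $(A,c)=0$.
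\end{proof}

\section{Morse index of the spherically symmetric family}\label{sec:index}

\subsection{Second variation}
Let $(a_\varphi,\Omega_\varphi)$ be the admissible solution of \eqref{eq:axial}. By \eqref{eq:axion} and \eqref{eq:E},
\begin{equation}\label{eq:J}
J_q(\varphi Y)=-\Box(\varphi Y)+\frac{2\alpha q}{r^4}\big(\alpha q\varphi-\lambda a_\varphi\big)Y,\qquad\Qq_q(\varphi Y)=\Ee(\varphi,a_\varphi,\Omega_\varphi),
\end{equation}
where the term $\lambda a_\varphi$ is absent if $\ell=0$. By Proposition~\ref{prop:nondeg}, this defines $J_q$ analytically for all $q\in\,]0,1[$.

\begin{lemma}\label{lem:J}
The operator $J_q$ is Fredholm of index zero, and is invertible outside a discrete subset of $]0,1[$. The forms $\Qq_q$ extend to functions of finite Dirichlet energy, as a continuous family of compact perturbations of $\int|\dd\phi|^2$, with kernel $\ker J_q$.
\end{lemma}

\begin{proof}
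The operator $J_q+\Box$ maps into $\Cc^2_{-15/4}$, so it is compact. This gives the Fredholm property. From \eqref{eq:energy}, we have $\lambda\|a_\varphi/r\|\leq2\alpha q\|\varphi/r\|$ in $L^2(\dd r)$, and $\int\varphi a_\varphi r^{-2}\dd r\geq0$. Hence
\begin{equation}\label{eq:bound}
\Big|\Qq_q(\phi)-\int|\dd\phi|^2\Big|\leq2\alpha^2q^2\int r^{-4}\phi^2 .
\end{equation}
The right-hand side is a compact form, by Hardy's inequality and Rellich's theorem. Continuity in $q$ follows from the coercivity in \eqref{eq:energy}, and the statement on the kernel from elliptic regularity.

By \eqref{eq:J}, the form $\Qq_q$ is positive in degree $\ell=0$. By \eqref{eq:bound}, it is positive whenever $\lambda\geq2\alpha^2q^2$. So $J_q$ is invertible for small $q$, and the analytic Fredholm theorem applies.
\end{proof}

The form $\Ee$ is convex in $a$ and concave in $\Omega$. We remove the concave direction by a Legendre transform. In the variable $x=1/r$, set
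\begin{multline*}
\widehat\Ee(\varphi,a,p)=\int_0^1\Big[f\varphi_x^2+\Big(\frac\lambda{x^2}+2\alpha^2q^2\Big)\varphi^2-4\alpha q\lambda\varphi a\\
+\lambda\Big(x^2fa_x^2+\lambda a^2+4x^2(qa-p)^2+\frac{4x^4f}{\lambda-2}\,p_x^2\Big)\Big]\dd x .
\end{multline*}
If $\ell=1$, then $p$ is required to be constant and the last term is omitted.

\begin{lemma}\label{lem:dual}
Let $\ell\geq1$, and let $\varphi$ and $a$ be admissible. Let $p$ be compactly supported if $\ell\geq2$, and constant if $\ell=1$. Then $\Qq_q(\varphi Y)\leq\widehat\Ee(\varphi,a,p)$. Moreover, $\Qq_q(\varphi Y)=\widehat\Ee(\varphi,a_\varphi,p_\varphi)$, where $p_\varphi=qa_\varphi-\frac14r^4\Omega_\varphi'$.
\end{lemma}

\begin{proof}
Write $\Omega=\Omega_\varphi$. By convexity in $a$, we have $\Qq_q(\varphi Y)\leq\Ee(\varphi,a,\Omega)$. Subtract $2\lambda\int(p\Omega)'\dd r=0$ from the right-hand side, and use
\begin{equation*}
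2(qa-p)\Omega'-\frac{r^4}4\Omega'^2\leq\frac{4(qa-p)^2}{r^4},\qquad-2p'\Omega-\frac{(\lambda-2)r^2}{4f}\Omega^2\leq\frac{4fp'^2}{(\lambda-2)r^2}.
\end{equation*}
The second inequality is only needed if $\ell\geq2$. By \eqref{eq:axial}, every step is an equality for $(a_\varphi,p_\varphi)$, and $p_\varphi$ is constant if $\ell=1$.
\end{proof}

\subsection{Harmonics of degree at least two}
For $\ell\geq2$, let $\sigma=\lambda+\frac14$ and
\begin{equation*}
\alpha_\ell^2=\frac{(\sigma-1)^2}{2\sigma-5}.
\end{equation*}
This sequence is increasing, and starts with $\alpha_2^2=\frac{147}{40}$ and $\alpha_3^2=\frac{675}{104}$.

\begin{proposition}\label{prop:high}
Let $Y$ have degree $\ell\geq2$. If $\alpha\leq\alpha_\ell$, then $\varphi\mapsto\Qq_q(\varphi Y)$ is positive definite for all $q\in\,]0,1[$. If $\alpha>\alpha_\ell$, its index tends to infinity as $q\to1$.
\end{proposition}

\begin{proof}
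Writing $v$ as a multiple of $(x/(1-x))^{1/2}$ and integrating by parts, we get the Hardy inequalities
\begin{equation*}
\int_0^1x^m(1-x)^2v_x^2\,\dd x\geq\int_0^1x^{m-2}\Big(\frac14-\frac m2(1-x)\Big)v^2\,\dd x .
\end{equation*}
We apply them to $v=\varphi,a_\varphi,p_\varphi$ with $m=0,2,4$, respectively. The boundary terms vanish by admissibility. Since $f\geq(1-x)^2$, the value of $\widehat\Ee$ is at least the integral of
\begin{multline*}
V_{x,q}(\varphi,a,p)=\Big(\frac\sigma{x^2}+2\alpha^2q^2\Big)\varphi^2-4\alpha q\lambda\varphi a\\
+\lambda\Big((\sigma-1+x)a^2+4x^2(qa-p)^2+\frac{4x^2w}{\lambda-2}\,p^2\Big),
\end{multline*}
where $w=2x-\frac74$. Note that $\lambda-2+w\geq\frac94+2x\geq4x$.

We may assume $\alpha>0$. Put $y=q^2x^2$ and $\beta=\sigma/(2\alpha^2)$. The minimum of $V_{x,q}$ over $\varphi$ and $p$ is $\lambda D(x,y)a^2$, where
\begin{equation*}
D(x,y)=\sigma-(1-x)+\frac{4yw}{\lambda-2+w}-\frac{2\lambda y}{\beta+y}.
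\end{equation*}
This expression increases with $\beta$. Furthermore,
\begin{equation*}
D(1,1)=\frac{(\sigma-1)^2}{\sigma-2}-\frac{2\lambda}{1+\beta}
\end{equation*}
vanishes exactly for $\beta=\sigma(\sigma-\frac52)/(\sigma-1)^2$, that is, for $\alpha=\alpha_\ell$.

This value of $\beta$ lies in $[\frac12,1]$. Since $\lambda\geq6$, it satisfies
\begin{equation*}
\frac{2\lambda}{\beta+1}-\frac{2\lambda y}{\beta+y}\geq\frac{2\lambda\beta}{(1+\beta)^2}(1-y)\geq\frac83(1-y).
\end{equation*}
The remaining terms of $D$ fall short of their value at $(1,1)$ by
\begin{align*}
(1-x)+\frac{1-y}{\sigma-2}+\frac{8y(1-x)(\lambda-2)}{(\sigma-2)(\lambda-2+w)}&\leq(1-x)(1+2x)+\frac{1-y}4\\
&\leq\frac74(1-y).
\end{align*}
So $D>0$ for $\alpha\leq\alpha_\ell$ and $q<1$, which proves the first claim.

If $\alpha>\alpha_\ell$, choose $v_0\in\R^3$ with $V_{1,1}(v_0)<0$. Its first entry is necessarily nonzero. Fix a nonzero $\zeta\in C_c^\infty(]1,2[)$, and let
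\begin{equation*}
v_L=(1-x)^{-1/2}\,\zeta\big(-L^{-1}\log(1-x)\big)\,v_0 .
\end{equation*}
For $q=1$ we have $f=(1-x)^2$, and $\widehat\Ee(v_L)=L\,V_{1,1}(v_0)\int\zeta^2+o(L)$ as $L\to\infty$. Taking for $L$ large powers of $2$, we obtain any prescribed number of triples with disjoint compact supports and $\widehat\Ee<0$. These inequalities persist for $q$ close to $1$. The second claim now follows from Lemma~\ref{lem:dual}.
\end{proof}

\subsection{Harmonics of degree one}

\begin{proposition}\label{prop:one}
Let $Y$ have degree $1$. The form $\varphi\mapsto\Qq_q(\varphi Y)$ is positive definite if $\alpha^2<\frac32(1+q^{-2})$, and in particular if $\alpha^2\leq3$. If $\alpha^2>3$, its index is positive for $q$ close to $1$.
\end{proposition}

\begin{proof}
The form $\Qq_q$ is affine in $\alpha^2$, and positive for $\alpha=0$. So we may assume $\alpha^2\geq3$. Recall that $f=1-2Mx+q^2x^2$. Writing $\varphi$ and $a$ as multiples of $x^2$ and $x$, we get
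\begin{align*}
\int_0^1 f\varphi_x^2\,\dd x&\geq\int_0^1\Big(-\frac2{x^2}+\frac{8M}x-6q^2\Big)\varphi^2\,\dd x,\\
\int_0^1 x^2fa_x^2\,\dd x&\geq\int_0^1\big(-2+6Mx-4q^2x^2\big)a^2\,\dd x .
\end{align*}
Consequently,
\begin{multline}\label{eq:one}
\widehat\Ee\geq\int_0^1\Big[\Big(\frac{8M}x+2(\alpha^2-3)q^2\Big)\varphi^2-8\alpha q\varphi a\\
+12Mxa^2-16qx^2ap+8x^2p^2\Big]\dd x,
\end{multline}
with equality if $\varphi/x^2$ and $a/x$ are constant.

Since $p$ is constant, we may replace $8x^2p^2$ by $\frac{32}3x^3p^2$ without changing the integral. Now drop the term containing $\alpha^2-3$, and complete the squares in $\varphi$ and $p$. This leaves
\begin{equation*}
\Big(12M-6q^2-\frac{2\alpha^2q^2}M\Big)\int_0^1xa^2\,\dd x=2\Big(3-\frac{\alpha^2q^2}M\Big)\int_0^1xa^2\,\dd x,
\end{equation*}
which proves the first claim.

For $q=1$ and $(\varphi,a,p)=(\frac3{2\alpha}x^2,x,\frac34)$, the equality case of \eqref{eq:one} gives $\widehat\Ee=3(3-\alpha^2)/(5\alpha^2)$. The second claim follows by continuity in $q$ and Lemma~\ref{lem:dual}.
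\end{proof}

\section{Bifurcating black holes}\label{sec:main}

\subsection{Local rigidity}
We begin with small couplings, where no symmetry besides stationarity is assumed.

\begin{theorem}\label{thm:rigid}
If $\alpha^2\leq3$, the family $g_q$ is locally rigid at every $q\in I$.
\end{theorem}

\begin{proof}
By \eqref{eq:J} and Propositions~\ref{prop:high} and \ref{prop:one}, the form $\Qq_q$ is positive definite. Apply Proposition~\ref{prop:criterion}.
\end{proof}

\subsection{Non-uniqueness}
To recognize the bifurcating metrics independently of coordinates, we use the Pontryagin scalar $\mathcal P=\langle W,*W\rangle$ of the Weyl tensor. It vanishes for every static metric.

\begin{lemma}\label{lem:pont}
Let $(q_j,\phi_j)\to(q_*,0)$ be as in Definition~\ref{def:bif}, with metrics $g_j$. Suppose that $\phi_j/\|\phi_j\|\to\phi_*$. Then the following hold for large $j$.
\begin{itemize}
\item[(i)] The metric $g_j$ is not static.
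\item[(ii)] If the stabilizer of $\phi_*$ in $\SO(3)$ is finite, every Killing field of the exterior of $g_j$ is a multiple of $\partial_t$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $\mathcal P(g_j)/\|\phi_j\|$ converge in $C^1_{\mathrm{loc}}$ to the variation $\dot{\mathcal P}$ determined by $\phi_*$. Write $\phi_*=\sum_i\varphi_iY_i$, with orthonormal harmonics of degrees $\ell_i\geq1$. By the proof of Proposition~\ref{prop:nondeg}, the corresponding variation of the metric is of type (A) up to gauge.

Up to a constant factor, $\mathcal P$ is the inner product of the electric and magnetic parts of $W$. On the background, the electric part is $(Mr-q^2)r^{-4}\operatorname{diag}(-2,1,1)$, and the magnetic part is zero. By the Codazzi equation, the radial component of the linearized magnetic part is, up to sign, the curl on the spheres of $K(\nu,\cdot)=\frac12r^2\Omega'\,\Xi$. Hence
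\begin{equation*}
\dot{\mathcal P}=C\,\frac{Mr-q^2}{r^4}\sum_i\lambda_i\,\Omega_{\varphi_i}'\,Y_i,\qquad C\neq0,
\end{equation*}
where $Mr-q^2>0$.

The equivariant map $\phi_*\mapsto\dot{\mathcal P}$ is injective. Indeed, if $\Omega_\varphi'=0$, then $\Omega_\varphi=0$. By \eqref{eq:axial}, both $a_\varphi$ and $\varphi$ are then constant, so $\varphi=0$. Thus $\dot{\mathcal P}\neq0$, which proves (i).

Suppose that (ii) fails along a subsequence. Choose Killing fields $\xi_j$ of $g_j$ such that, at a fixed point, $\dd t(\xi_j)=0$ and the $1$-jet of $\xi_j$ has unit norm. By the equations of Killing transport, a subsequence converges locally to a nonzero Killing field $\xi$ of $g_{q_*}$. The Killing algebra of $g_{q_*}$ is $\R\partial_t\oplus\mathfrak{so}(3)$, so $\xi$ is a rotation. From $\xi_j\mathcal P(g_j)=0$ we get $\xi\dot{\mathcal P}=0$. By injectivity, $\xi\phi_*=0$, a contradiction.
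\end{proof}

\begin{lemma}\label{lem:charges}
Suppose, in addition, that the $\phi_j$ are invariant under a subgroup of $\SO(3)$ that fixes no nonzero vector. Then, for large $j$, the black hole $g_j$ has the same mass, angular momentum and charges as a nonextremal RN black hole. The same is true with the mass replaced by the product of surface gravity and horizon area.
\end{lemma}

\begin{proof}
The metric and the form $F$ inherit the symmetry of $\phi_j$. On each coordinate sphere, the angular momentum integrals define an invariant vector, so they vanish. The charges are $P=Q=q_j/\sqrt2$.

The Komar mass is the sum of a horizon term and an integral of the Ricci tensor. By the field equations, this integral is continuous in our norms. So the masses converge to $\frac12(1+q_*^2)>q_*$. Finally, the nonextremal RN black holes with $P=Q=q_j/\sqrt2$ realize every mass larger than $q_j$. They also realize every positive value of the product of surface gravity and area.
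\end{proof}

\begin{theorem}\label{thm:nonunique}
Let $\alpha^2>\frac{147}{40}$. There is a sequence of bifurcation values converging to $1$, from each of which axisymmetric, non-static black holes bifurcate. Each of these has the same mass, angular momentum, charges and asymptotic dilaton as a RN black hole. In particular, black hole uniqueness fails, also in the formulation of \cite{yaz}.
\end{theorem}

\begin{proof}
Let $\Gamma\subset\SO(3)$ be the stabilizer of the $x_3$-axis as an unoriented line. It fixes the harmonic $3x_3^2-1$ of degree $2$, and no nonzero vector. By Proposition~\ref{prop:high}, $N^\Gamma(q)\to\infty$ as $q\to1$. So $N^\Gamma$ jumps at a sequence of degeneracy values converging to $1$. Apply Proposition~\ref{prop:criterion} and Lemmas~\ref{lem:pont} and \ref{lem:charges}.
\end{proof}

\begin{theorem}\label{thm:nonstatic}
For every $\alpha^2>3$, axisymmetric, non-static black holes with nonrotating horizon bifurcate from the family $g_q$.
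\end{theorem}

\begin{proof}
All our horizons are nonrotating, by Lemma~\ref{lem:gauge}. In view of Theorem~\ref{thm:nonunique}, we may assume $\alpha^2\leq\frac{147}{40}<\frac92$. Let $\Gamma=\SO(2)$. By Propositions~\ref{prop:high} and \ref{prop:one}, the form $\Qq_q$ is positive definite at $q^2=\frac12$, while $N^\Gamma(q)>0$ for $q$ close to $1$. So $N^\Gamma$ jumps at some point of $]1/\sqrt2,1[\,\subset I$. Apply Proposition~\ref{prop:criterion} and Lemma~\ref{lem:pont}.
\end{proof}

\subsection{Loss of axial symmetry}
We now take $\Gamma$ finite.

\begin{theorem}\label{thm:nosym}
Let $\alpha^2>\frac{147}{40}$. There is a sequence of bifurcation values converging to $1$, from each of which bifurcate non-static black holes whose only Killing fields are the multiples of $\partial_t$. Each of these has the same mass, angular momentum, charges and asymptotic dilaton as a RN black hole.
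\end{theorem}

\begin{proof}
Suppose first that $\alpha>\alpha_3$. Let $\Gamma\subset\SO(3)$ be the tetrahedral group, which fixes the harmonic $x_1x_2x_3$. By Proposition~\ref{prop:high}, $N^\Gamma(q)\to\infty$ as $q\to1$. Let $\phi_*$ be a nonzero $\Gamma$-invariant element of $\ker J_q$. The Lie algebra of its stabilizer is $\Gamma$-invariant. It is not all of $\mathfrak{so}(3)$, because $\Qq_q$ is positive in degree zero. As $\Gamma$ acts irreducibly on $\mathfrak{so}(3)$, the stabilizer is finite.

Suppose next that $\alpha_2<\alpha\leq\alpha_3$. Let $\Gamma\subset\OO(3)$ be generated by the diagonal matrices in $\SO(3)$ and the reflection that exchanges $x_1$ and $x_2$. For the action in Proposition~\ref{prop:O3}, the $\Gamma$-invariant harmonics of degree at most $2$ are the multiples of $x_1^2-x_2^2$. By Proposition~\ref{prop:high}, again $N^\Gamma(q)\to\infty$, and $\Qq_q$ is positive in all degrees $\ell\geq3$. So every nonzero $\Gamma$-invariant element of $\ker J_q$ has the form $\varphi(r)(x_1^2-x_2^2)$, and its stabilizer is finite.

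In both cases, $\Gamma\cap\SO(3)$ fixes no nonzero vector. The result follows from Proposition~\ref{prop:criterion} and Lemmas~\ref{lem:pont} and \ref{lem:charges}.
\end{proof}

\begin{remark}
These solutions are analytic, and their matter fields satisfy the dominant energy condition. They do not contradict Hawking's theorem, which produces an axial Killing field only when the horizon rotates. It is the staticity theorem of \cite{sw} that does not extend.
\end{remark}

\section{Remarks on the range of couplings}\label{sec:final}

By Theorems~\ref{thm:rigid} and \ref{thm:nonstatic}, the Kaluza--Klein value $\alpha^2=3$ is the exact threshold for bifurcation from the family $g_q$. The constant $\frac{147}{40}$ is sharp in the following narrower sense.

\begin{proposition}
Let $\alpha^2\leq\frac{147}{40}$, and let $\Gamma\subset\SO(3)$ be a closed subgroup that fixes no nonzero vector. Then no $\Gamma$-invariant solutions bifurcate at any $q\in I$.
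\end{proposition}

\begin{proof}
A $\Gamma$-invariant function has no component of degree $1$. By \eqref{eq:J} and Proposition~\ref{prop:high}, the operator $J_q$ is invertible on such functions. The Implicit Function Theorem applies.
\end{proof}

For $3<\alpha^2\leq\frac{147}{40}$, no symmetry forces the angular momentum of the solutions in Theorem~\ref{thm:nonstatic} to vanish. So they need not share their conserved quantities with a RN black hole. Whether uniqueness holds in this interval remains open.

\end{document}
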